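\documentclass[reqno, 10pt]{amsart}

\usepackage[top=3.5cm, bottom=3.5cm, left=3.2cm, right=3.2cm]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}
\numberwithin{thm}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ran}{\operatorname{Ran}}

\title{Ground State Energy of Dilute Bose Gas in Non-Binding Potential Case}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Lieb and Yngvason conjectured that a three dimensional dilute Bose gas of density $\rho$ has energy density $4\pi a\rho^2$ to leading order, whenever the potential has positive scattering length $a$ and no many-body bound states. We prove this when the absence of bound states is stable under small perturbations. The attractive part need not be small, and hard cores and integrable tails are allowed. For bounded potentials of finite range we also obtain the Lee--Huang--Yang formula, by showing that the scattering length determines the energy density up to $O(\rho^{3-\eta})$ for every $\eta>0$. Exactly at the binding threshold the conjecture can fail: we construct a potential with an integrable tail, with $a>0$ and no bound states, whose energy density vanishes at all low densities.
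\end{abstract}

\maketitle

\section{Introduction}

For repulsive interactions, the ground state energy of a dilute Bose gas is known to two orders. The leading term $4\pi a\rho^2$ of the energy density is due to Dyson \cite{D} and to Lieb and Yngvason \cite{LY}. The correction predicted by Lee, Huang, and Yang \cite{LHY} was proved as an upper bound in \cite{YY, BCS} and as a lower bound in \cite{FS1, FS2}. The upper bound for hard cores is recent \cite{BB1, BB2}.

Much less is known when the potential has an attractive part. It was conjectured in \cite{LY} that the leading term is unchanged if $a>0$ and there is no $n$-body bound state for any $n$. The second condition does not follow from the first \cite{B}. Lee \cite{L} proved the lower bound for $V_1-\lambda V_2$ with $\lambda$ small. Yin \cite{Y} proved it for shallow or narrow negative parts, with relative error $\rho^{1/17}$, and obtained the upper bound for finite range potentials with $a>0$. To our knowledge these are still the best results, and the second order term was not known for any potential with a negative part. In this paper, we remove the smallness condition and find the second order term.

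For $n$ particles and a function $v$ on $\R^3$, we write
\begin{equation}
T=-\sum_{j=1}^n\Delta_j, \qquad [v]=\sum_{i<j}^n v(x_i-x_j), \qquad H(v)=H_n(v)=T+[v].
\end{equation}
An inequality between such operators in which $n$ is not specified is meant in the form sense on $\R^{3n}$, for every $n$. Let $B_r$ be the open ball of radius $r$ about the origin, and let $h=H(1_{B_1})$.

\begin{defn}[Non-binding potential]
An even measurable potential $V$ is \emph{admissible} if, for some $r_0\geq0$, we have $V=+\infty$ on $B_{r_0}$ and $|V|\leq u$ elsewhere, where $u$ is bounded, integrable, and radially non-increasing. It is \emph{non-binding} if $H(V)\geq0$, and \emph{strictly non-binding} if $H(V)\geq\eps h$ for some $\eps>0$. Its scattering length $a=a(V)$ is given by
\begin{equation} \label{scat}
8\pi a=\inf_{\phi-1\in\dot H^1(\R^3)}\cE_V(\phi), \qquad \cE_V(\phi)=\int_{\R^3}\big(2|\nabla\phi|^2+V|\phi|^2\big).
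\end{equation}
\end{defn}

\begin{defn}[The ground state energy]
Let $E(N,L,V)$ be the ground state energy of $H_N(V)$ for Bosons in $\Lambda=[0,L]^3$ with Dirichlet boundary conditions. The energy density is
\begin{equation}
e(\rho,V)=\lim_{L\to\infty,\; N/L^3\to\rho}L^{-3}E(N,L,V).
\end{equation}
\end{defn}

If $V$ is non-binding and $V\leq0$ outside $B_R$, the usual subadditivity argument \cite{R} shows that the limit exists and is convex in $\rho$, and that
\begin{equation} \label{tile}
E(N,L,V)\geq (L+R)^3\,e\big(N/(L+R)^3,V\big).
\end{equation}
For general strictly non-binding potentials, the existence of the limit is checked in Section \ref{sec6}.

Our main theorem is the following.

\begin{thm} \label{main}
Let $V$ be admissible and strictly non-binding, with scattering length $a>0$.

a) As $\rho\to0$, $e(\rho,V)=4\pi a\rho^2(1+o(1))$.

b) If $V$ is bounded and compactly supported, there exists $\eta_0>0$ such that
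\begin{equation} \label{lhy}
e(\rho,V)=4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+O(\rho^{\frac12+\eta_0})\Big).
\end{equation}
\end{thm}

We deduce it from the known repulsive case by a comparison theorem, which appears to be new even for non-negative potentials.

\begin{thm} \label{univ}
Let $V_0$ and $V_1$ be even, bounded, compactly supported, and strictly non-binding, with the same scattering length $a>0$. Then for every $\eta>0$,
\begin{equation}
e(\rho,V_0)-e(\rho,V_1)=O(\rho^{3-\eta}) \quad\text{as } \rho\to0.
\end{equation}
\end{thm}

The word ``strictly'' cannot be dropped from Theorem \ref{main} a).

\begin{thm} \label{counter}
There exists a bounded, continuous, spherically symmetric, admissible potential $V$ with the following properties. Its scattering length is positive. For every $n$ there is $\eps_n>0$ such that $H_n(V)\geq\eps_nT$, so there are no bound states, even at zero energy. Nevertheless, $e(\rho,V)=0$ for all sufficiently small $\rho$.
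\end{thm}

\begin{rem}
Let $V=V_1-\lambda V_2$, where $V_1,V_2\geq0$ are admissible, $V_2$ is bounded, and $V_1$ has a positive lower bound near the origin. This includes the potentials of \cite{L}. Let $\lambda_c$ be the supremum of those $\lambda$ for which $V$ is non-binding. Lemma \ref{dom} shows that $\lambda_c>0$ and that $V$ is strictly non-binding for $0\leq\lambda<\lambda'<\lambda_c$, because
\[
H(V)=\tfrac{\lambda}{\lambda'}H(V_1-\lambda'V_2)+\big(1-\tfrac{\lambda}{\lambda'}\big)H(V_1)\geq c\,h .
\]
For $\lambda>\lambda_c$, widely spaced copies of a state of negative energy give an energy density at most $-c\rho$. Thus the hypothesis of strict non-binding leaves out only the threshold $\lambda_c$ itself.
\end{rem}

\begin{rem}
For bounded spherically symmetric $V$, the hypothesis $a>0$ is automatic. Seiringer \cite{S} proved that such a potential has $a\geq0$ if it is non-binding. We apply this to $(V-\eps1_{B_1})/(1-\eps)$ and use the concavity of (\ref{scat}) in $V$.
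\end{rem}

\begin{rem}
Three questions are left open. The potential in Theorem \ref{counter} has infinite range, and we do not decide the threshold case for finite range. For hard cores and tails we obtain only the leading term. Finally, the term of order $\rho^3$ is expected to depend on more than $a$, so the exponent $3$ in Theorem \ref{univ} should be optimal, but our error is slightly too large to reach the term $\rho^3\log\rho$ predicted in \cite{W}.
\end{rem}

\begin{rem}
The letters $c$ and $C$ denote positive constants independent of the volume and of the small parameters $\rho,\mu,\nu$, unless a subscript says otherwise. We write $\la x\ra=(1+|x|^2)^{1/2}$, $\la X\ra_\Psi=\la\Psi,X\Psi\ra$, and $n(\Omega)$ for the number of particles in $\Omega$.
\end{rem}

\section{Outline of the Proof}

\emph{Step 1: A local energy inequality. (Lemma \ref{local}.)}

We work with a small chemical potential $\mu$. We cut out the particles near a few given points, use the non-binding condition for them, and bound the rest by the ground state energy. As in \cite{CLY, L}, we average over the position of the cut. The result is a Hardy type inequality for the excitation energy, uniformly in the volume.

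\vskip8pt

\emph{Step 2: Bounds on the $k$-particle densities. (Theorem \ref{dens}.)}

Exponential weights, as in Agmon's method \cite{A}, turn Step 1 into rough bounds on the densities of all low energy states. Each density also satisfies an elliptic inequality, of the kind introduced in \cite{HO}, whose source is the next density. A bounded positive supersolution of the $k$-body problem removes the potential from this inequality. Iterating, we find that the $k$-particle density is $O(\mu^{k-\eta})$.

\vskip8pt

\emph{Step 3: The pair density at short distances. (Lemma \ref{contact}.)}

By Step 2, a close pair rarely meets a third particle. We deduce that the pair density at short distances is proportional to the square of the scattering solution, up to $O(\mu^{3-\eta})$. In the physics literature the constant of proportionality is, up to normalization, Tan's contact \cite{T}.

\vskip8pt

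\emph{Step 4: Deformation of the potential. (Theorems \ref{univ} and \ref{main}.)}

We join two potentials by a path along which the scattering length is constant. By Step 3 and the variational principle, the energy hardly changes along the path. Hard cores and tails are then treated by approximation.

\vskip8pt

\emph{Step 5: The threshold. (Theorem \ref{counter}.)}

We add weak attractions of longer and longer range, of the type studied in \cite{LP}, to a repulsive potential. They are chosen by a variational procedure in the spirit of Israel's construction of phase transitions \cite{I}. At the resulting threshold there is a liquid of zero energy, although no finite cluster is bound.

\section{Local Energy Estimates} \label{sec3}

We begin with a rough form of the lower bound of \cite{D, LY}.

\begin{lem} \label{neu}
Let $v\geq0$, and suppose that $v\geq v_0>0$ for $r_1<|x|<r_2$. In a cube $Q$ of side length $\ell\geq2r_2$ with Neumann boundary conditions,
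\[
H_n(v)\geq cn\min\{(n-1)\ell^{-3},1\}.
\]
If $r_1=0$, then $H_n(v)\geq cn(n-1)\ell^{-3}$. Here $c$ depends only on $v_0,r_1,r_2$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{neu}]
For $y\in Q$, an octant of the shell $r_1<|x-y|<r_2$ lies in $Q$. Let $\psi_Q$ be the mean of $\psi$ on $Q$. The Sobolev inequality $\|\psi-\psi_Q\|_{L^6(Q)}\leq C\|\nabla\psi\|_{L^2(Q)}$ gives
\[
\ell^{-3}\int_Q|\psi|^2\leq C|\psi_Q|^2+C\int_Q|\nabla\psi|^2\leq C\int_Q\big(|\nabla\psi|^2+v(x-y)|\psi|^2\big).
\]
Applying this to each particle, we get $H_n(v)\geq c(n-1)\ell^{-3}$. If we divide $Q$ into $p^3$ cubes of side length at least $2r_2$ and drop the interactions between them, we get $H_n(v)\geq c(n-p^3)p^3\ell^{-3}$. The largest permitted $p$ with $p^3\leq n/2$ gives the first claim. If $r_1=0$ and $n\geq C\ell^3$, we divide $Q$ into $O(\ell^3)$ cubes of diameter less than $r_2$. The potential energy alone is then at least $cn^2\ell^{-3}$.
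\end{proof}

For a function $\omega\geq0$ on $\R^3$, define
\[
h_\omega=-\sum_i\nabla_i\cdot\omega(x_i)\nabla_i+\frac12\sum_{i\neq j}\omega(x_i)1(|x_i-x_j|<1).
\]

\begin{lem} \label{dom}
a) If $\ell\geq1$ and $\omega(x)\leq e^{|x-y|/\ell}\omega(y)$ for all $x,y$, then
\[
\sum_{i\neq j}\omega(x_i)1(|x_i-x_j|\leq\ell)\leq C\ell^3h_\omega .
\]

b) If $u\geq0$ is radially non-increasing, then $[u]\leq C(\|u\|_1+\|u\|_\infty)h$.

c) If $v\geq0$ has a positive lower bound near the origin, then $h\leq C_vH(v)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{dom}]
Consider the eight grids of cubes of side length $4\ell$ that differ by translations in $\{0,2\ell\}^3$. Every ball of radius $\ell$ lies in a cube of one of them, and $\omega$ varies by a bounded factor on each cube. We apply Lemma \ref{neu} to the particles in each cube and sum. This proves a), and the same argument with cubes of a fixed size proves c). By a), $[1_{B_\ell}]\leq C(1+\ell^3)h$ for all $\ell>0$. Writing $u$ as a superposition of such functions gives b).
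\end{proof}

For $R\geq1$ and $0<\eps\leq\frac12$, let $\cV(R,\eps)$ be the set of even potentials with
\begin{equation}
|V|\leq\eps^{-1}1_{B_R}, \qquad H(V)\geq\eps h .
\end{equation}
Until the end of Section \ref{sec5}, $V\in\cV(R,\eps)$, and constants depend on $V$ only through $R$ and $\eps$. Let $L\geq2$, and let $\cF$ be the Bosonic Fock space over $L^2(\Lambda)$, with number operator $N$. Wave functions are extended by zero outside $\Lambda$. For $\mu>0$ we put
\begin{equation}
E_0=\inf\operatorname{spec}\,(H(V)-\mu N), \qquad A=H(V)-\mu N-E_0\geq0
\end{equation}
on $\cF$, with Dirichlet boundary conditions. Since $H(V)\geq cN(N-1)L^{-3}$ by Lemma \ref{neu}, $E_0$ is finite and $A$ has compact resolvent.

Given points $y_1,\dots,y_k\in\R^3$, not necessarily distinct, let
\[
d(x)=\min_j|x-y_j|, \qquad G(x)=\sum_j\la x-y_j\ra^{-1/2}, \qquad q(x)=\frac1{G(x)}\sum_j\la x-y_j\ra^{-5/2}.
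\]
Differentiation, the Schwarz inequality, and Jensen's inequality give, respectively,
\begin{equation} \label{Gq}
-\Delta G\geq\tfrac14qG, \qquad |\nabla\log G|^2\leq\tfrac14q, \qquad q\geq(G/k)^4 .
\end{equation}

\begin{lem} \label{local}
There exist $\nu_0\in(0,1)$, $c_1$, and $C$, independent of $k$ and the $y_j$, such that for $0<\mu\leq\nu\leq\nu_0$ and $\xi=\nu^{-1/2}$,
\begin{equation} \label{hardy}
A+Ck\nu^{1/2}\geq c_1\sum_iq(x_i)1(d(x_i)\leq2\xi).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{local}]
For $r>0$ and $0<\theta<1$, let $\vartheta(x)=\frac\pi2\min\{1,(d(x)-r)_+/(\theta\xi)\}$. For an $n$-particle function $\Psi$ and $S\subset\{1,\dots,n\}$, let
\[
\Psi_S=\Psi\prod_{i\in S}\cos\vartheta(x_i)\prod_{i\notin S}\sin\vartheta(x_i).
\]
By the IMS localization formula, $\la A\ra_\Psi=\sum_S\la A\ra_{\Psi_S}-\la\sum_i|\nabla\vartheta(x_i)|^2\ra_\Psi$. In the term with $\Psi_S$, the particles outside $S$ contribute at least $E_0$ to $H(V)-\mu N$. Those in $S$ contribute at least $\eps h-\mu|S|$, where $h$ acts on these particles only. An interacting pair can be split between $S$ and its complement only if both members lie in the layer $\Omega_r=\{r-R\leq d\leq r+\theta\xi+R\}$. Hence
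\[
A\geq\eps h_{1(d<r-1)}-C\theta^{-2}\nu\sum_i1(d(x_i)\leq r+\theta\xi)-\eps^{-1}\sum_{i\neq j}1(x_i\in\Omega_r)1(|x_i-x_j|\leq R).
\]
We integrate this against $\xi^{-1}e^{-r/\xi}dr$ over $r>0$. With $\omega=e^{-d/\xi}$ and $\xi\geq R$, we get
\[
A\geq\frac\eps e\,h_\omega-C\theta^{-2}\nu\sum_i\omega(x_i)-C\Big(\theta+\frac R\xi\Big)\sum_{i\neq j}\omega(x_i)1(|x_i-x_j|\leq R).
\]
By Lemma \ref{dom} a), the last term is absorbed by the first if $\theta$ and $\nu_0$ are small. Thus $A\geq ch_\omega-C\nu\sum_i\omega(x_i)$.

Next, tile $\R^3$ by cubes $Q$ of side length $\xi/2$. For every $\delta>0$,
\[
\nu\, n(Q)\leq\delta\xi^{-3}n(Q)(n(Q)-1)+C_\delta\nu^{1/2}.
\]
We multiply by $\sup_Q\omega$ and sum over $Q$. Since $\sum_Q\sup_Q\omega\leq Ck$, Lemma \ref{dom} a) with $\ell=\xi$ gives
\begin{equation} \label{number}
\nu\sum_i\omega(x_i)\leq C\delta h_\omega+C_\delta k\nu^{1/2}.
\end{equation}
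It follows that $A+Ck\nu^{1/2}\geq ch_\omega$.

Finally, the first inequality in (\ref{Gq}) implies $-\Delta\geq q/4$ on $L^2(\R^3)$. Applied to $\sqrt\omega\,\psi$, this gives
\[
\int\omega|\nabla\psi|^2\geq\frac18\int\omega q|\psi|^2-\frac\nu4\int\omega|\psi|^2 .
\]
We use this for each particle and apply (\ref{number}) once more. This proves the lemma.
\end{proof}

\section{Upper Bound of Particle Densities} \label{sec4}

Let $0<\mu\leq\nu\leq\nu_0$, $\xi=\nu^{-1/2}$, and $P_\nu=1(A\leq\nu)$. The range of $P_\nu$ is finite dimensional and is spanned by bounded eigenfunctions, each with a fixed particle number. Let $a_x$ be the annihilation operator at $x$. For $\phi\in\Ran P_\nu$ and $X=(x_1,\dots,x_k)$, let
\[
\phi_k(X)=a_{x_1}\cdots a_{x_k}\phi\in\cF, \qquad \rho_k(X)=\|\phi_k(X)\|^2 .
\]
We define
\begin{equation}
M_k=M_k(\nu)=\sup_{\phi\in\Ran P_\nu,\ \|\phi\|=1}\ \sup_{Y\in\R^{3k}}\int_{|X-Y|<1}\rho_k(X)\,dX .
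\end{equation}
The goal of this section is the following theorem.

\begin{thm} \label{dens}
For every $k\geq1$ and $\eta>0$, $M_k(\nu)\leq C_{k,\eta}\nu^{k-\eta}$, uniformly in $L$ and in $0<\mu\leq\nu\leq\nu_0$.
\end{thm}

We first derive two rough bounds.

\begin{lem} \label{rough}
a) For normalized $\phi\in\Ran P_\nu$, $1\leq\ell\leq\xi$, and $y\in\R^3$,
\[
\la n(y+B_\ell)^k\ra_\phi\leq C_k(1+\ell^2\nu^{1/2})^k .
\]

b) There exists $\sigma_0>0$, independent of $k$, such that $M_k\leq C_k\nu^{\sigma_0k}$ for all $k$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{rough}]
Let $\Omega\subset\{d\leq2\xi\}$, and let $u\geq0$ be a Lipschitz function vanishing outside $\Omega$. Suppose that on $\Omega$,
\begin{equation} \label{weight}
|\nabla u|^2\leq\tfrac12c_1q, \qquad q\geq(5\ell^2)^{-1}.
\end{equation}
Let $F=\exp\sum_iu(x_i)$, and choose a normalized $\phi\in\Ran P_\nu$ that maximizes $\|F\phi\|$. Since $A\phi\in\Ran P_\nu$ and $\|A\phi\|\leq\nu$, we have $\|FA\phi\|\leq\nu\|F\phi\|$. Therefore
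\[
\la A\ra_{F\phi}=\operatorname{Re}\la F\phi,FA\phi\ra+\Big\la\sum_i|\nabla u(x_i)|^2\Big\ra_{F\phi}\leq\nu\|F\phi\|^2+\Big\la\sum_i|\nabla u(x_i)|^2\Big\ra_{F\phi}.
\]
With (\ref{hardy}) and (\ref{weight}), this gives $\la n(\Omega)\ra_{F\phi}\leq m\|F\phi\|^2$, where $m=Ck\ell^2\nu^{1/2}$. Hence configurations with $n(\Omega)\leq2m$ carry at least half of $\|F\phi\|^2$, and
\begin{equation} \label{agmon}
\|F\phi\|^2\leq2\exp\big(2\lfloor2m\rfloor\|u\|_\infty\big).
\end{equation}
By the choice of $\phi$, this holds for every normalized vector in $\Ran P_\nu$.

For a), use the single point $y$, so that $q=\la x-y\ra^{-2}$. Take $\Omega=y+B_{2\ell}$ and $u=\beta\min\{1,(2-|x-y|/\ell)_+\}$, where $\beta>0$ is a small constant. Then (\ref{agmon}) gives $\la e^{2\beta n(y+B_\ell)}\ra_\phi\leq2e^{C\ell^2\nu^{1/2}}$, which implies a).

For b), fix $Y=(y_1,\dots,y_k)$ and choose $\ell=c_k\nu^{-1/4}$ so that $m=\frac14$. Since $M_k\leq C_k$ by a), we may assume that $\nu$ is small, depending on $k$. Take
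\[
\Omega=\{G>k\ell^{-1/2}\}, \qquad u=\beta\log_+(\ell^{1/2}G/k).
\]
On $\Omega$ we have $d<\ell$. By (\ref{Gq}), condition (\ref{weight}) holds with $\beta$ independent of $k$. Thus $\|F\phi\|^2\leq2$. Where $d<1$ we have $G\geq\frac12$, so $e^{2u}\geq z:=(\ell^{1/2}/2k)^{2\beta}\geq2$. With $n=n(\{d<1\})$, we obtain
\[
\int_{|X-Y|<1}\rho_k\leq\la n(n-1)\cdots(n-k+1)\ra_\phi\leq C_kz^{-k}\la z^n\ra_\phi\leq C_kz^{-k}.
\]
This proves b) with $\sigma_0=\beta/4$.
\end{proof}

The next lemma concerns a fixed number of particles in the whole space.

\begin{lem} \label{super}
For every $k$ there is a translation invariant Lipschitz function $w$ on $\R^{3k}$ such that $1\leq w\leq C_k$ and $H_k(V)w\geq0$ in the weak sense.
\end{lem}

\begin{proof}[Proof of Lemma \ref{super}]
We use induction on $k$, for all classes $\cV(R,\eps)$ at once. For $k=1$, take $w=1$. Let $k\geq2$ and $\theta=1-\eps/2$. Then $V/\theta\in\cV(R,\eps/2)$.

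Let $\pi=\{S,S^c\}$ be a partition of $\{1,\dots,k\}$ into two non-empty sets. Let $V_\pi$ be the sum of the interactions within $S$ and within $S^c$, and let $d_\pi=\min_{i\in S,j\notin S}|x_i-x_j|$. The product of the functions given by the induction hypothesis is a function $w_\pi$ with $1\leq w_\pi\leq C$ and $(T+V_\pi/\theta)w_\pi\geq0$. For $\delta>0$, the function
\[
s_\pi=\delta+\sum_{i\in S,\,j\notin S}\la x_i-x_j\ra^{-1}
\]
is superharmonic. Put $u_\pi=w_\pi^\theta s_\pi^{1-\theta}$. Then
\[
\frac{-\Delta u_\pi}{u_\pi}=\theta\,\frac{-\Delta w_\pi}{w_\pi}+(1-\theta)\frac{-\Delta s_\pi}{s_\pi}+\theta(1-\theta)\Big|\nabla\log\frac{w_\pi}{s_\pi}\Big|^2\geq-V_\pi .
\]

Let $u=\min_\pi u_\pi$ and $\Sigma=\{\max_\pi d_\pi\leq1/\delta\}$. Outside $\Sigma$ we have $u\leq C\delta^{1-\theta}$, whereas $u_\pi\geq\la R\ra^{\theta-1}$ whenever $d_\pi\leq R$. Fix $\delta$ so small that the first bound is less than the second. Near a point outside $\Sigma$, $u$ is then a minimum of functions $u_\pi$ with $d_\pi>R$, and for these $V_\pi=[V]$. A minimum of supersolutions is a supersolution, so $H_k(V)u\geq0$ outside $\Sigma$. For the same reason, $-\Delta u\geq-C$ everywhere. Hence $H_k(V)u\geq-C1_\Sigma$.

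Modulo translations, $\Sigma$ is a compact subset of $\R^{3k-3}$, because its configurations have diameter at most $k/\delta$. On $\R^{3k-3}$ we have $\eps T\leq H_k(V)\leq CT$, the upper bound by Hardy's inequality. Therefore $\la v,H_k(V)v\ra-2\int_\Sigma v$ has a minimizer $v\geq0$ in $\dot H^1(\R^{3k-3})$, with $\|\nabla v\|_2\leq C$ and $H_k(V)v=1_\Sigma$. By the Sobolev inequality, the $L^2$ norms of $v$ on unit balls are uniformly bounded. Since $|\Delta v|\leq Cv+1$, interior elliptic estimates show that $v$ and $\nabla v$ are bounded. As $u\geq\delta^{1-\theta}$, a multiple of $u+Cv$ has the required properties.
\end{proof}

\begin{lem} \label{rec}
For $1\leq\ell\leq c_k\xi$,
\begin{equation} \label{recursion}
M_k\leq C_k\big(\ell^{-3}+\nu^{1/2}\ell^{-1}\big)^k+C_k\ell^2M_{k+1}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{rec}]
Let $\phi\in\Ran P_\nu$ be normalized. Commuting the annihilation operators through $A$ gives, on $\Lambda^k$,
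\begin{equation} \label{hier}
\big(H_k(V)+A+U(X)-k\mu\big)\phi_k(X)=(A\phi)_k(X), \qquad U(X)=\sum_{i=1}^k\int V(x_i-y)a_y^*a_y\,dy .
\end{equation}
Here $H_k(V)$ acts on $X$, while $A$ and $U(X)$ act on $\cF$. Note that
\[
\la\phi_k,U\phi_k\ra=\sum_i\int V(x_i-y)\rho_{k+1}(X,y)\,dy .
\]
Let $\zeta\geq0$ be a test function on $\R^{3k}$. We pair (\ref{hier}) with $\zeta\phi_k$, which vanishes on $\partial\Lambda^k$, and use $A\geq0$. This gives
\begin{equation} \label{weak}
\int\Big(\operatorname{Re}\la\nabla(\zeta\phi_k),\nabla\phi_k\ra+\zeta[V]\rho_k\Big)\leq\int\zeta S,
\end{equation}
where $S=k\mu\rho_k+|\la\phi_k,U\phi_k\ra|+\|\phi_k\|\,\|(A\phi)_k\|$. The integral of $S$ over any unit ball is at most $C_k(\nu M_k+M_{k+1})$.

Let $w$ be as in Lemma \ref{super} and $g=\rho_k/w^2$. The left side of (\ref{weak}) equals
\[
\int\Big(\tfrac12w^2\nabla\zeta\cdot\nabla g+\zeta w^2\|\nabla(\phi_k/w)\|^2\Big)+\int\Big(\nabla w\cdot\nabla(\zeta wg)+[V]w\,\zeta wg\Big).
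\]
The second integral is non-negative, so $-\nabla\cdot(w^2\nabla g)\leq2S$ on $\R^{3k}$.

The operator $-\nabla\cdot w^2\nabla$ is uniformly elliptic, and we use two standard facts about it. Its Dirichlet Green function in a ball is at most $C|X-X'|^{2-3k}$ \cite{LSW}. The supremum of a subsolution on a ball is at most $C$ times the mean of its positive part on the doubled ball \cite[Theorem 4.1]{HL}. In the ball $|X-Y|<2\ell$, write $g$ as the Green potential of $2S$ plus a subsolution that does not exceed $g$. We obtain
\[
\int_{|X-Y|<1}\rho_k\leq C_k\ell^{-3k}\int_{|X-Y|<2\ell}\rho_k+C_k\ell^2(\nu M_k+M_{k+1}).
\]
The integral on the right is at most $\la\prod_jn(y_j+B_{2\ell})\ra_\phi$, which we bound by H\"older's inequality and Lemma \ref{rough} a). We take the supremum over $Y$ and $\phi$. The term $C_k\ell^2\nu M_k$ is absorbed on the left if $c_k$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dens}]
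Suppose that, for some $0<\sigma<1$, we have $M_k\leq C_k\nu^{\sigma k}$ for all $k$. Let $0<x<\sigma/2$, $\ell=\nu^{-x}$, and $s=\min\{3x,\frac12+x\}$. Note that $s\geq2x$. For small $\nu$, (\ref{recursion}) reads $M_k\leq C_k\nu^{sk}+C_k\nu^{-2x}M_{k+1}$. Iterating $J$ times,
\[
M_k\leq C_{k,J}\Big(\sum_{j=0}^{J-1}\nu^{sk+(s-2x)j}+\nu^{\sigma k+(\sigma-2x)J}\Big)\leq C_{k,J}'\nu^{sk}
\]
if $J$ is large. For $\nu$ bounded away from zero, the same bound follows from $M_k\leq C_k$. Thus $\sigma$ can be replaced by any positive number below $\min\{3\sigma/2,(1+\sigma)/2\}$. Starting from Lemma \ref{rough} b), we reach any $\sigma<1$ in finitely many steps.
\end{proof}

\section{Comparison of Ground State Energies} \label{sec5}

Let $K=-2\Delta+V$ on $\R^3$. The inequality $H_2(V)\geq\eps T$ gives $K\geq-2\eps\Delta$. Hence (\ref{scat}) has a unique minimizer $f$, which is real and satisfies $\|\nabla f\|_2\leq C$. With $g_0(x)=(8\pi|x|)^{-1}$,
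\begin{equation} \label{f}
Kf=0, \qquad f+g_0*(Vf)=1, \qquad \int Vf=8\pi a .
\end{equation}
For a function $s$ on $\R^3$ with values in a Hilbert space $\cH$, let $\|s\|_*=\sup_y\|s\|_{L^2(y+B_1;\cH)}$.

\begin{lem} \label{two}
Let $0<\kappa\leq1$, and let $\hat A\geq\kappa$ be a self-adjoint operator on $\cH$. Suppose that $\psi\in L^2(\R^3;\cH)$ is even and $(K+\hat A)\psi=s\in L^2(\R^3;\cH)$. Then
\begin{equation} \label{two1}
\|\psi\|_{H^1(B_R)}\leq C\kappa^{-1}\|s\|_* .
\end{equation}
If also $\hat A\leq2\kappa$, there exists $\psi_0\in\cH$ with $\|\psi_0\|\leq C\kappa^{-1}\|s\|_*$ such that
\begin{equation} \label{two2}
\big\|\,\|\psi(\cdot)\|^2-\|\psi_0\|^2f^2\,\big\|_{W^{1,1}(B_R)}\leq C\kappa^{-1}\log(2/\kappa)\,\|s\|_*^2 .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{two}]
Let $B=B_{2R}$ and $m=(\hat A/2)^{1/2}$. The operator $(-2\Delta+\hat A)^{-1}$ is convolution with $g(x)=e^{-m|x|}/(8\pi|x|)$. We claim that for $v\in L^2(B;\cH)$,
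\begin{equation} \label{inv}
\|v\|_{L^2(B)}\leq C\|v+g*(Vv)\|_{L^2(B)},
\end{equation}
and that the same holds with $g_0$ in place of $g$. Indeed, $z=g*(Vv)$ satisfies $(K+\hat A)z=V(v+z)$. Pairing with $z$ and using Hardy's inequality, we get $2\eps\|\nabla z\|_2^2\leq C\|\nabla z\|_2\|v+z\|_{L^2(B)}$. Hence $\|z\|_{L^2(B)}\leq C\|v+z\|_{L^2(B)}$, which gives (\ref{inv}). The argument also applies with $\hat A=0$.

We have $\psi+g*(V\psi)=g*s$ and $\int\|g(x)\|dx\leq\kappa^{-1}$. Thus (\ref{inv}) gives $\|\psi\|_{L^2(B)}\leq C\kappa^{-1}\|s\|_*$. Testing the equation with $\zeta^2\psi$, where $\zeta$ is a cutoff in $B$, gives (\ref{two1}).

Now let $\hat A\leq2\kappa$ and
\[
\psi_0=\int_{|y|>4R}g(y)s(y)\,dy+\frac m{8\pi}\int V\psi .
\]
It satisfies the stated bound. For $x\in B$, we have $\|g_0(x-y)-g(x-y)-m/8\pi\|\leq C\kappa$ when $y\in B$, and
\[
\big\|\tfrac12g(y-x)+\tfrac12g(y+x)-g(y)\big\|\leq C|y|^{-3}e^{-c\sqrt\kappa|y|} \quad\text{when } |y|>4R .
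\]
Since $s$ is even, $g*s(x)=\int\frac12(g(y-x)+g(y+x))s(y)dy$. It follows that
\[
\|\psi+g_0*(V\psi)-\psi_0\|_{L^2(B)}\leq C\log(2/\kappa)\|s\|_*+C\kappa\|\psi\|_{L^2(B)}\leq C\log(2/\kappa)\|s\|_* .
\]
By (\ref{f}), the left side is $\|v+g_0*(Vv)\|_{L^2(B)}$ for $v=\psi-f\psi_0$. So (\ref{inv}) gives $\|v\|_{L^2(B)}\leq C\log(2/\kappa)\|s\|_*$. Since $Kv=s-\hat A\psi$, and the right side has norm at most $C\|s\|_*$ in $L^2(B)$, the same bound holds for $\|v\|_{H^1(B_R)}$. The left side of (\ref{two2}) is at most $C\|v\|_{H^1(B_R)}(\|\psi\|_{H^1(B_R)}+\|v\|_{H^1(B_R)})$, and the lemma follows.
\end{proof}

Let $\Psi$ be a normalized ground state of $A$ with a fixed particle number. We use the notation of Section \ref{sec4} with $\phi=\Psi$, and define the pair density
\[
\varrho(x)=\int\rho_2(y+x/2,\,y-x/2)\,dy, \qquad\text{so that}\quad \la[v]\ra_\Psi=\frac12\int v\varrho .
\]

\begin{lem} \label{contact}
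For $0<\mu\leq\nu_0/2$ and $\eta>0$, there is a number $0\leq\Gamma\leq C_\mu L^3$ such that
\begin{equation}
\|\varrho-\Gamma f^2\|_{W^{1,1}(B_R)}\leq C_\eta\mu^{3-\eta}L^3+C_\mu L^2 .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{contact}]
Let $0\leq\chi\leq1$ be smooth, supported in the interior of $\Lambda$, and equal to $1$ at distance at least $1$ from $\partial\Lambda$, with derivatives bounded uniformly in $L$. Put $x_1=y+x/2$ and $x_2=y-x/2$. We regard $\psi=\chi(x_1)\chi(x_2)\Psi_2(x_1,x_2)$ as an even function of $x$ with values in $\cH=L^2(\R^3_y;\cF)$. Let $\hat A=A-\frac12\Delta_y+\mu\geq\mu$. By (\ref{hier}),
\[
(K+\hat A)\psi=s:=3\mu\psi-\chi(x_1)\chi(x_2)U\Psi_2+s_\partial,
\]
where $s_\partial$ contains the derivatives of $\chi$. By Theorem \ref{dens} and (\ref{weak}), the integrals of $\|\Psi_2\|^2$ and $\|\nabla\Psi_2\|^2$ over unit balls in $\R^6$ are uniformly bounded. Counting the unit balls near the boundary, we get
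\begin{equation} \label{bdry}
\|s_\partial\|_*^2\leq CL^2, \qquad \big\|\varrho-\|\psi(\cdot)\|^2\big\|_{W^{1,1}(B_R)}\leq CL^2 .
\end{equation}

Let $\kappa_*$ be the number of the form $2^j\mu$ in $(\nu_0/2,\nu_0]$. For $\kappa=\mu,2\mu,\dots,\kappa_*/2$, let $\Pi_\kappa=1(\kappa\leq\hat A<2\kappa)$, and let $\Pi_{\kappa_*}=1(\hat A\geq\kappa_*)$. These projections commute with $K$, and $\|\psi(x)\|^2=\sum_\kappa\|\Pi_\kappa\psi(x)\|^2$.

Let $\kappa<\kappa_*$. Since $A\leq\hat A$ and the two operators commute, $\Pi_\kappa=\Pi_\kappa P_{2\kappa}$. Moreover, $|U|\leq Cn(\Omega)$ with $\Omega=(x_1+B_R)\cup(x_2+B_R)$. Therefore
\[
\|P_{2\kappa}U\Psi_2\|^2\leq\big\|P_{2\kappa}|U|P_{2\kappa}\big\|\,\la\Psi_2,|U|\Psi_2\ra\leq CM_1(2\kappa)\int_\Omega\rho_3(x_1,x_2,z)\,dz .
\]
We integrate over $y$, and over $x$ in a unit ball. By Theorem \ref{dens} and $\mu\leq\kappa$,
\[
\|\Pi_\kappa s\|_*^2\leq CL^3\big(\mu^2M_2(\mu)+M_1(2\kappa)M_3(\mu)\big)+CL^2\leq C_\eta\kappa\mu^{3-2\eta}L^3+CL^2 .
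\]
For $\kappa=\kappa_*$, we use $\|U\Psi_2\|^2\leq C\int_\Omega\rho_3+C\int_{\Omega^2}\rho_4$ to get $\|s\|_*^2\leq C_\eta\mu^{3-\eta}L^3+CL^2$.

Now apply (\ref{two2}) to $\Pi_\kappa\psi$ for $\kappa<\kappa_*$, and (\ref{two1}) to $\Pi_{\kappa_*}\psi$. Let $\Gamma$ be the sum of the numbers $\|\psi_0\|^2$ thus obtained. There are $O(\log(1/\mu))$ values of $\kappa$. With (\ref{bdry}), we find
\[
\|\varrho-\Gamma f^2\|_{W^{1,1}(B_R)}\leq C_\eta\log^2(2/\mu)\,\mu^{3-2\eta}L^3+C_\mu L^2 .
\]
Since $\eta$ is arbitrary, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{univ}]
Choose $R$ and $\eps$ such that $V_0,V_1\in\cV(R,\eps)$. This class also contains $\tilde V_t=(1-t)V_0+tV_1$ for $0\leq t\leq1$. By (\ref{scat}), $a(\tilde V_t)$ is Lipschitz and concave in $t$, so $a\leq a(\tilde V_t)\leq C$. Let
\[
s_t=a/a(\tilde V_t)\in[c,1], \qquad V_t(x)=s_t^{-2}\tilde V_t(x/s_t).
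\]
This path joins $V_0$ to $V_1$, and $a(V_t)=a$ for all $t$. By scaling, $H(V_t)\geq\eps H(s_t^{-2}1_{B_{s_t}})$. So by Lemma \ref{dom} c), all $V_t$ lie in one class $\cV(R,\eps')$. Since $\int V_tg=s_t\int\tilde V_t(x)g(s_tx)dx$, we have
\begin{equation} \label{lip}
\Big|\int(V_{t'}-V_t)g\Big|\leq C|t'-t|\,\|g\|_{W^{1,1}(B_R)} .
\end{equation}

Let $f_t$ be the scattering solution of $V_t$. We pair the equation $(-2\Delta+V_{t'})(f_t-f_{t'})=(V_{t'}-V_t)f_t$ with $f_t-f_{t'}$ and use (\ref{lip}). This gives $\|f_t-f_{t'}\|_{H^1(B_R)}\leq C|t'-t|$. By (\ref{f}), $\int V_{t'}f_{t'}f_t=8\pi a-2\int\nabla f_{t'}\cdot\nabla f_t$, which is symmetric in $t$ and $t'$. Hence
\begin{equation} \label{second}
\int(V_{t'}-V_t)f_t^2=\int(V_{t'}-V_t)f_t(f_t-f_{t'})=O(|t'-t|^2).
\end{equation}

Let $E_0(t)$ be the value of $E_0$ for $V_t$. We use a ground state for $V_t$ as a trial state for $V_{t'}$. By Lemma \ref{contact}, (\ref{lip}), and (\ref{second}),
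\[
E_0(t')-E_0(t)\leq\frac12\int(V_{t'}-V_t)\varrho\leq|t'-t|\big(C_\eta\mu^{3-\eta}L^3+C_\mu L^2\big)+C_\mu L^3|t'-t|^2 .
\]
Summing over finer and finer partitions of $[0,1]$, in both directions, we obtain
\begin{equation} \label{gc}
|E_0(1)-E_0(0)|\leq C_\eta\mu^{3-\eta}L^3+C_\mu L^2 .
\end{equation}

Since $H(V_t)\geq cN(N-1)L^{-3}$, only $N=O(L^3)$ contributes to $E_0(t)$. Thus $L^{-3}E_0(t)$ converges to $\min_{\rho\geq0}(e(\rho,V_t)-\mu\rho)$ as $L\to\infty$. The same bound and a product trial state give $c\rho^2\leq e(\rho,V_t)\leq C\rho^2$. Given a small $\rho$, let $\mu$ be a subgradient of the convex function $e(\cdot,V_0)$ at $\rho$. Then $0<\mu\leq C\rho$, and (\ref{gc}) gives
\[
e(\rho,V_0)-\mu\rho=\min_{\rho'}\big(e(\rho',V_0)-\mu\rho'\big)\leq e(\rho,V_1)-\mu\rho+C_\eta\rho^{3-\eta}.
\]
Exchanging $V_0$ and $V_1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} b)]
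Let $V_1=s^{-2}1_{B_s}$, with $s$ chosen so that $a(V_1)=a$. It is strictly non-binding by Lemma \ref{dom} c). For non-negative, spherically symmetric, compactly supported potentials, (\ref{lhy}) holds as a lower bound if the potential is in $L^1$ \cite[Theorem 1.2]{FS1}, and as an upper bound if it is in $L^3$ \cite[Theorem 1.1]{BCS}. So (\ref{lhy}) holds for $V_1$, and Theorem \ref{univ} transfers it to $V$.
\end{proof}

\section{Hard Cores and Integrable Tails} \label{sec6}

To treat a hard core, we replace it by a finite barrier and then remove the particles that enter it. As in \cite{D}, we use nearest neighbor distances. Let $V$ be admissible and supported in $B_R$, with $r_0>0$. Let $V^\circ$ equal $V$ outside $B_{r_0}$ and $0$ inside, and let $h_M=h+M[1_{B_{r_0}}]$.

\begin{lem} \label{delete}
For every $\delta>0$, the following holds for all large $M$. For any $n$ and $\Psi\in H^1(\R^{3n})$ there are functions $\Psi_S$, $S\subset\{1,\dots,n\}$, such that $\sum_S|\Psi_S|^2=|\Psi|^2$ and
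\[
\sum_S\la H_S(V)\ra_{\Psi_S}\leq\la H(V^\circ)+\delta h_M\ra_\Psi, \qquad \sum_S(n-|S|)\|\Psi_S\|^2\leq\delta\la h_M\ra_\Psi .
\]
Here $H_S(V)$ is the Hamiltonian of the particles in $S$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{delete}]
Let $\tau>0$ be small, $M\geq\tau^{-4}$, and $t_i=\min_{j\neq i}|x_i-x_j|$. We claim that
\begin{equation} \label{hardycore}
\sum_ip(t_i)\leq Ch_M, \qquad\text{where } p(t)=\big((t-r_0)_++\tau^2\big)^{-2}1(t\leq2r_0).
\end{equation}
For $t_i<r_0$ we use $p\leq M$. Otherwise, fix the other particles and let $x_i$ move in the Voronoi cell of $x_j$. This cell is convex, and $t_i$ is the radial variable about $x_j$. Integration by parts on a ray gives, for $r_0\leq b\leq2r_0$,
\[
\int_{r_0}^bp|g|^2dt\leq4\int_{r_0}^b|g'|^2dt+2\tau^{-2}|g(r_0)|^2\leq C\int_{r_0-\tau^2}^b|g'|^2dt+CM\int_{r_0-\tau^2}^{r_0}|g|^2dt .
\]
The radial Jacobian varies by a bounded factor on this range, so (\ref{hardycore}) follows.

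Let $\vartheta(t)=\pi/2$ for $t\leq r_0$ and $\vartheta(t)=0$ for $t\geq r_0+\tau$. In between, let $\vartheta$ be an affine function of $\log(t-r_0+\tau^2)$, chosen to make $\vartheta$ continuous. Define
\[
\Psi_S=\Psi\prod_{i\in S}\cos\vartheta(t_i)\prod_{i\notin S}\sin\vartheta(t_i).
\]
It vanishes if two particles of $S$ are closer than $r_0$. By (\ref{hardycore}), the IMS error is $2\sum_i\vartheta'(t_i)^2\leq C(\log\tau)^{-2}h_M$. The number of removed particles is at most $\sum_i1(t_i<r_0+\tau)\leq C\tau^2h_M$.

Removing particles changes the potential energy by at most $C\sum_i1(t_i<r_0+\tau)n_i$, where $n_i$ is the number of other particles within distance $R$ of $x_i$. Tile $\R^3$ by cubes $Q$ of diameter $r_0/2$, and let $J$ bound the number of cubes that meet a ball of radius $R$. If $n_i>2J$, then $n_i\leq2\sum_Q(n(Q)-1)_+$, summed over the cubes that meet the ball about $x_i$. By the Schwarz inequality,
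\[
\sum_in_i1(n_i>2J)\leq C\sum_Qn(Q)(n(Q)-1)\leq CM^{-1}h_M .
\]
The change of the potential energy is therefore at most $C(\tau^2+M^{-1})h_M$. Choosing $\tau$ small proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} a)]
Let $H(V)\geq\eps h$ with $\eps\leq\frac12$. For large $R$, let $V^R$ be $V$ cut off outside $B_R$. Then $|V-V^R|\leq\min\{u,u(R)\}$. By Lemma \ref{dom} b),
\[
(1-\delta_R)H(V)\leq H(V^R)\leq(1+\delta_R)H(V), \qquad\text{with } \delta_R\to0 \text{ as } R\to\infty .
\]
Hence $V^R$ is strictly non-binding, $e(\rho,V)$ exists, and $e(\rho,V^R)=(1+O(\delta_R))e(\rho,V)$ uniformly in $\rho$. The functionals $\cE_{V^R}$ are uniformly coercive on $1+\dot H^1$, so $a(V^R)\to a$. Thus we may assume that $V$ has compact support. If $r_0=0$, part b) applies.

Let $r_0>0$ and $V_M=V^\circ+M1_{B_{r_0}}$. We apply Lemma \ref{delete} to the non-binding potential $(V-\eps1_{B_1})/(1-\eps)$. For large $M$ this gives
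\[
(1-\eps)T+[V^\circ]-\eps[1_{B_1\setminus B_{r_0}}]+\tfrac\eps2h_M\geq0,
\]
and hence $H(V_M)\geq\frac\eps2h_M$. So $V_M$ is strictly non-binding. Also $a(V_M)\uparrow a$, since the minimizers are bounded in $1+\dot H^1$ and their weak limits vanish on $B_{r_0}$. By part b), $e(\rho,V_M)=4\pi a(V_M)\rho^2(1+o(1))$ for each large $M$. Since $V\geq V_M$, this gives the lower bound.

For the upper bound, apply Lemma \ref{delete} to $V$ and to the $N$-particle ground state $\Psi$ of $H(V_M)$ in $\Lambda$. We get
\[
\sum_S\|\Psi_S\|^2E(|S|,L,V)\leq(1+2\delta/\eps)E(N,L,V_M),
\]
and the mean of $N-|S|$ is at most $(2\delta/\eps)E(N,L,V_M)$. The function $e(\cdot,V)$ is convex and non-decreasing. So (\ref{tile}) and Jensen's inequality give $e(\rho-C_M\rho^2,V)\leq(1+2\delta/\eps)e(\rho,V_M)$ for small $\rho$. Since $a(V_M)\leq a$ and $\delta$ is arbitrary, the upper bound follows.
\end{proof}

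\section{Liquid at the Binding Threshold} \label{sec7}

Fix a continuous, radially non-increasing function $J$ that is positive on $B_1$, vanishes elsewhere, and has integral $1$. Let $J_\ell(x)=\ell^{-3}J(x/\ell)$. Fix also a continuous, spherically symmetric $W_1\geq0$, not identically zero, with support in $2\leq|x|\leq3$. For a small $r>0$ to be chosen, let
\[
W=W_1+J_r .
\]
Let $\cC_\ell$ be the cone of functions $U=\sum_is_iJ_{\ell_i}$ with $s_i\geq0$, $\ell_i\geq\ell$, and $|U|:=\sum_is_i<\infty$. Define
\[
F_n(U)=\sup_{0\neq\Phi\in C_0^\infty(\R^{3n})}\frac{\la[U]\ra_\Phi}{\la H_n(W)\ra_\Phi}, \qquad F(U)=\sup_nF_n(U).
\]
These functionals are monotone, subadditive, and homogeneous. Finally, let $n_i$ be the number of other particles within distance $\ell$ of $x_i$, and let $N_\ell=\#\{i:n_i\geq\ell^3\}$.

\begin{lem} \label{W}
There are constants $c_0$, $C_1$, $\ell_0$ independent of $r\leq\frac1{10}$, and $C_r$ depending on $r$, such that with $b=c_0/r$ the following hold for $U\in\cC_{\ell_0}$ and $\ell\geq\ell_0$.

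a) $b|U|\leq F(U)\leq C_r|U|$.

b) If $|U|\leq1/C_1$, then $a(W-U)\geq a(W_1)/2>0$.

c) $[J_\ell]\leq C_1H(W)+C_rN_\ell$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{W}]
The upper bound in a) follows from Lemma \ref{dom} b) and c). For the lower bound, consider the points of $2r\Z^3$ within distance $\frac12$ of $6\Z^3$. Put one particle in the Dirichlet ground state of the ball of radius $r/2$ about each of them. All distances then lie in $[r,2)\cup(3,\infty)$, so $[W]=0$. The kinetic energy is $Cr^{-2}$ per particle. For $\ell$ larger than an absolute constant, $\sum_{j\neq i}J_\ell(x_i-x_j)\geq cr^{-3}$ for each $i$. Larger and larger finite portions of this configuration give $F(U)\geq c|U|/r$.

For $\phi\in1+\dot H^1$ and $\ell\geq1$, the Sobolev inequality gives
\[
\int J_\ell|\phi|^2\leq2+C\|\nabla\phi\|_2^2\leq C\cE_{W_1}(\phi),
\]
because $\cE_{W_1}(\phi)\geq8\pi a(W_1)>0$. This proves b).

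For c), note that $[J_\ell]\leq C\ell^{-3}\sum_in_i$. Assign each particle to a cube $Q$ of side length $4\ell$ that contains $x_i+B_\ell$, using the eight grids in the proof of Lemma \ref{dom}. The terms with $n_i<\ell^3$ assigned to $Q$ add up to at most $C\ell^{-3}n(Q)\min\{n(Q)-1,\ell^3\}$. By Lemma \ref{neu} for $W_1$, this is bounded by $C$ times the energy in $Q$.

Next, divide $Q$ into at most $C'(\ell/r)^3$ cubes of diameter at most $r/2$. If $n(Q)\geq2C'(\ell/r)^3$, the energy due to $J_r$ in $Q$ is at least $c\ell^{-3}n(Q)^2$, with $c$ independent of $r$. This bounds the terms with $n_i\geq2C'(\ell/r)^3$. The remaining terms add up to at most $Cr^{-3}N_\ell$.
\end{proof}

We now fix $r$ so that $b\geq4(C_1+1)$. From here on, constants may depend on $r$. Let $\ell_j=8^j\ell_0$.

\begin{lem} \label{U}
There exists $U\in\cC_{\ell_0}$ such that $F_n(U)<F(U)$ for every $n$, and
\begin{equation} \label{slope}
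F(U+j^{-1}J_{\ell_j})>F(U)+\frac b{4j} \quad\text{for all large } j .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{U}]
Let $D(U)=F(U)-\frac b2|U|$, so that $D(U)\geq\frac b2|U|$. Start from $U_1=0$. Given $U_j$, let
\[
d_j=\inf_{U'\in\cC_{\ell_j}}D(U_j+U').
\]
Choose $U_j'\in\cC_{\ell_j}$ with $D(U_j+U_j')\leq d_j+4^{-j}$, and put $U_{j+1}=U_j+U_j'+2^{-j}J_{\ell_j}$. Then $d_{j+1}\leq D(U_{j+1})\leq d_j+C2^{-j}$. Hence $D(U_i)\leq d_j+C2^{-j}$ for all $i>j$. In particular $|U_i|$ is bounded, and $U_i$ increases to some $U\in\cC_{\ell_0}$. By Lemma \ref{W} a), $D(U_i)\to D(U)$.

Since $U-U_j\in\cC_{\ell_j}$, we have $D(U+j^{-1}J_{\ell_j})\geq d_j\geq D(U)-C2^{-j}$. This implies (\ref{slope}).

Similarly, $D(U_{j+1})\geq d_j\geq D(U_j+U_j')-4^{-j}$, so that
\[
F(U)\geq F(U_{j+1})\geq F(U_j)+\tfrac b22^{-j}-4^{-j}.
\]
On the other hand, the Sobolev inequality gives $F_n(J_\ell)\leq C_n\|J_\ell\|_{3/2}\leq C_n\ell^{-1}$. Hence $F_n(U)\leq F(U_j)+C_n8^{-j}$. Taking $j$ large, we get $F_n(U)<F(U)$.
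\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $U$ be as in Lemma \ref{U}, $\tilde U=U/F(U)$, and $V=W-\tilde U$. This potential is bounded, continuous, spherically symmetric, and admissible. Since $|\tilde U|\leq1/b$, Lemma \ref{W} b) gives $a(V)>0$. Moreover,
\[
H_n(V)\geq\big(1-F_n(U)/F(U)\big)H_n(W)\geq\eps_nT .
\]

By (\ref{slope}), for each large $j$ there is $\Phi=\Phi_j$ with $\la H(W)\ra_\Phi=1$ and $\la[U]+j^{-1}[J_\ell]\ra_\Phi\geq F(U)+b/(4j)$, where $\ell=\ell_j$. Since $\la[U]\ra_\Phi\leq F(U)$ and $\la[J_\ell]\ra_\Phi\leq C$, we get $\la[J_\ell]\ra_\Phi\geq b/4$ and $\la H(V)\ra_\Phi\leq C/j$. By Lemma \ref{W} c) and the choice of $r$,
\begin{equation} \label{Phi}
\la N_\ell\ra_\Phi\geq c, \qquad \la H(V)\ra_\Phi\to0 \quad\text{as } j\to\infty .
\end{equation}

Let $\rho_*=10^{-4}$, and suppose that $\gamma:=e(\rho_*,V)/\rho_*>0$. By convexity, $e(\rho,V)\geq\gamma(\rho-\rho_*)$ for all $\rho$. Since $V\leq0$ outside $B_3$, (\ref{tile}) gives, for large $\ell$ and all $n$,
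\begin{equation} \label{cube}
E(n,10\ell,V)\geq\gamma(n-\ell^3/4).
\end{equation}
We will contradict (\ref{Phi}) by cutting the crowded cubes out of $\Phi$.

Take a grid of cubes $Q$ of side length $10\ell$. Let $0\leq\chi_Q\leq1$ vanish outside $Q$ and equal $1$ at the points of $Q$ whose distance from $\partial Q$ is at least $\sqrt\ell$. We choose it so that $\chi_Q$ and $(1-\chi_Q^2)^{1/2}$ have Lipschitz constants $O(\ell^{-1/2})$. Let $m_Q=\sum_i\chi_Q(x_i)^2$. Let $\vartheta(m)$ be $0$ for $m\leq\ell^3/2$, $\pi/2$ for $m\geq\ell^3$, and linear in between.

We localize in two steps. First we select a set $\mathcal S$ of cubes, with amplitude
\[
\prod_{Q\in\mathcal S}\sin\vartheta(m_Q)\prod_{Q\notin\mathcal S}\cos\vartheta(m_Q).
\]
Then each particle $i$ receives the label $Q\in\mathcal S$ with amplitude $\chi_Q(x_i)$, or the label $0$ with amplitude $(1-\sum_{Q\in\mathcal S}\chi_Q(x_i)^2)^{1/2}$. In both steps the squares of the amplitudes sum to one. Only cubes with $m_Q\geq\ell^3/2$ contribute to the IMS error. By Lemma \ref{neu}, this error is therefore at most
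\[
C\ell^{-1}\sum_Qn(Q)1(n(Q)\geq\ell^3/2)\leq C\ell^{-4}\sum_Qn(Q)(n(Q)-1)\leq C\ell^{-1}H(W).
\]

We average over the translations of the grid. Two particles at distance $|x|$ can have different labels for at most a fraction $\min\{1,C(\sqrt\ell+|x|)/\ell\}$ of the translations. The product of this fraction with $\tilde U(x)$ is at most $C\ell^{-1/2}\tilde U(x)+\min\{\tilde U(x),\tilde U(\sqrt\ell)\}$. By Lemma \ref{dom}, the interaction between particles with different labels is thus at least $-o(1)H(W)$ on average.

The particles with label $0$ have non-negative energy, since $V$ is non-binding. For those with label $Q$ we use (\ref{cube}). Denoting the average over the translations by $\mathbb E$, we obtain
\[
\la H(V)\ra_\Phi+o(1)\geq\gamma\,\mathbb E\Big\la\sum_Q\sin^2\vartheta(m_Q)\,(m_Q-\ell^3/4)\Big\ra_\Phi\geq\frac\gamma2\,\mathbb E\Big\la\sum_Qm_Q1(m_Q\geq\ell^3)\Big\ra_\Phi .
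\]
For a fraction $(3/5)^3$ of the translations, a given particle lies at distance at least $2\ell$ from the boundary of its cube $Q$. If this particle is counted in $N_\ell$, then $m_Q\geq\ell^3$, and the particle contributes $1$ to $m_Q$. The right side is therefore at least $c\gamma\la N_\ell\ra_\Phi$, which contradicts (\ref{Phi}).

Hence $e(\rho_*,V)=0$. Since $e(\cdot,V)$ is convex and non-negative, and vanishes at $0$, it vanishes on $[0,\rho_*]$.
\end{proof}

\end{document}
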